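# The singularities of energy minimizing maps from four dimensions into the two-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all minimizing tangent maps $\mathbb R^4\to S^2$, with no assumption on their singular sets. This proves a conjecture of Gianocca, Guerra and Ziener. It also shows that the crossings of singular curves allowed by the Hardt–Lin structure theorem never occur. We then classify all entire minimizers $\mathbb R^4\to S^2$.

## 1. Results

A map $u\in W^{1,2}_{\rm loc}(\Omega,S^2)$ is a *minimizer* if no compactly supported modification lowers $\int|du|^2$. "Homogeneous" means homogeneous of degree zero. Identify $\mathbb R^4$ with the quaternions $\mathbb H$, and $S^2$ with the unit sphere of $\operatorname{Im}\mathbb H$. Put
$$
\Psi(x)=\frac{\operatorname{Im}x}{|\operatorname{Im}x|},\qquad 
\Phi_a(x)=\frac{\bar x i x-a}{|\bar x i x-a|}\quad(a\in\operatorname{Im}\mathbb H),\qquad \Phi=\Phi_0 .
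$$
The map $\Psi$ is singular along a line, and $\Phi$ is the cone over the Hopf fibration. For $a\ne0$, the map $\Phi_a$ is singular along a round circle.

### Previous results

- Brezis, Coron and Lieb [BCL] proved that the nonconstant homogeneous minimizers $\mathbb R^3\to S^2$ are the maps $Qy/|y|$ with $Q\in O(3)$. Almgren and Lieb [AL] classified entire minimizers on $\mathbb R^3$ and proved that singular points are uniformly separated.
- Hardt and Lin [HL] proved that in dimension four the singular set is locally a finite set together with finitely many Hölder curves, *with finitely many crossings*. Miśkiewicz [Mi] extended the regularity of the top stratum to higher dimensions.
- Coron and Gulliver [CG] proved that $\Phi$ is minimizing.
- Building on Rivière [Ri], Gianocca, Guerra and Ziener [GGZ, Theorem 1.2] proved that $\Phi$ is, up to isometries, the only nonconstant homogeneous minimizer $\mathbb R^4\to S^2$ that is *smooth away from the origin*. They conjectured that $\Psi$ is the only other one [GGZ, Remark 1.6]. They also explained why the usual stability inequality seems unable to handle nonisolated singularities.

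### New results

**Theorem A.** *Up to orthogonal transformations of domain and target, the nonconstant homogeneous minimizers $\mathbb R^4\to S^2$ are exactly $\Psi$ and $\Phi$.*

**Theorem B.** *Up to isometries of domain and target, the nonconstant minimizers $\mathbb R^4\to S^2$ are exactly $\Psi$ and the maps $\Phi_a$.*

**Theorem C.** *Let $u:\Omega\subset\mathbb R^4\to S^2$ be a minimizer.*

1. *Each singular point is either isolated, with Hopf tangent maps, or has a neighbourhood in which $\operatorname{sing}u$ is a single embedded open Hölder arc. In particular, singular curves have no crossings or junctions.*
2. *There is a universal $c>0$ such that singular points $x,x'$ with $|x-x'|\le c\operatorname{dist}(x,\partial\Omega)$ lie in the same connected component of $\operatorname{sing}u$.*

The new part of Theorem A is the case of nonisolated singularities. We include short proofs of the isolated case and of the minimality of the models, and claim no novelty for them.

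### Method

Let $\lambda\ge\mu$ be the two largest singular values of a map into $S^2$. Georgakopoulos, Magliaro, Mari and Savas-Halilaj [GMMS] prove rigidity for smooth harmonic maps $S^3\to S^2$ by applying the maximum principle to the conformality defect $(\lambda-\mu)^2$, under a pinching hypothesis.

We apply this idea to the defect integrated over the small two-spheres linking a singular ray. There no pinching is needed, and the defect decays quadratically (§3). This decay allows us to use *unbounded* variations, modelled on a Green function, which move the singular rays (§§4–5).

Averaging over radial projections goes back to [HKL], and averaging over conformal fields of the target to [SU2]. The role of the constant term of the Green function is as in Schoen's work on the Yamabe problem [Sc].

## 2. Preliminaries

We use the following known facts.

**(F1) Regularity theory** [SU1, Si]. The singular set of a minimizer in dimension four is closed and has dimension at most one. The ratio $\Theta(x,r)=r^{-2}\int_{B_r(x)}|du|^2$ is nondecreasing in $r$, and is constant only if $u$ is homogeneous about $x$. Its limit as $r\to0$ is called the density at $x$.

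Minimizers with locally bounded energies subconverge strongly in $W^{1,2}_{\rm loc}$ to a minimizer. The convergence is smooth near regular points of the limit. Tangent maps at singular points are nonconstant homogeneous minimizers. A tangent map of a homogeneous minimizer at $p\neq0$ is invariant under translations along $p$.

**(F2)** The Brezis–Coron–Lieb theorem stated above.

**(F3) Universal energy bound** ([HKL]; see also [MMS]). A minimizer $B_{2r}(x)\to S^2$ satisfies $\Theta(x,r)\le C$, with $C$ universal.

**(F4)** [BW, Theorem 5.1]. A smooth harmonic map $S^3\to S^2$ with $\lambda\equiv\mu$ equals $g\circ\Phi$ after an isometry of $S^3$, for some weakly conformal $g:S^2\to S^2$.

**(F5)** ([U]; see also [CWZ, §1]). The harmonic map $\Phi|_{S^3}$ has index $4$ and nullity $8$. Its Jacobi fields come from rotations of $S^3$ and Möbius transformations of $S^2$, so they are integrable.

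### The models are minimizing

We use a null Lagrangian, in the spirit of [L]. For an $S^2$-valued map $u$, define by quaternion multiplication
$$
Du(\xi)=du(\xi u)-du(\xi)\,u,\qquad \xi\in\mathbb H .
$$
Let $(e_k)$ be an orthonormal basis of $\mathbb H$. Since $\partial_lu\times\partial_ku$ is parallel to $u$, expanding the square gives
$$
\tfrac12|Du|^2=|du|^2-\sum_{k,l}\big\langle e_k(\partial_lu\times\partial_ku),e_l\big\rangle. \tag{1}
$$
The sum is a constant linear combination of $2\times2$ minors of $du$. Its integral is therefore unchanged by compactly supported modifications. Hence **minimizing $\int|du|^2$ is equivalent to minimizing $\int|Du|^2$.**

Consider a nonzero polynomial
$$
\phi(x)=\bar xq_2x+\operatorname{Im}(q_1x)+q_0,\qquad q_0,q_2\in\operatorname{Im}\mathbb H,\quad q_1\in\mathbb H. \tag{2}
$$
Up to an isometry of the domain, $u=\phi/|\phi|$ is a constant, $\Psi$, or some $\Phi_a$; when $q_2\neq0$, complete the square. In particular $u\in W^{1,2}_{\rm loc}$.

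The vector $|\phi|\,du(\xi)$ is the orthogonal projection of $(2\bar xq_2+q_1)\xi$ onto $\{1,u\}^\perp$. This projection commutes with right multiplication by $u$. Thus $Du=0$, and all these maps are minimizers.

The densities of $\Psi$ and $\Phi$ at the origin are $4\pi^2$ and $8\pi^2$, respectively.

## 3. A maximum principle for the conformality defect

Let $u:\mathbb R^4\to S^2$ be a homogeneous minimizer and let $f=u|_{S^3}$. Write $D_r(p)$ for geodesic balls in $S^3$.

**Lemma 1.** *The map $f$ has finitely many singular points. At each singular point $p$, for all small $r$, the map $f|_{\partial D_r(p)}$ has degree $\pm1$, and*
$$
e(r):=\int_{\partial D_r(p)}|df|^2-8\pi\qquad\text{satisfies}\qquad 0\le e(r)\le Cr^2 .
$$

*Proof.* For $\omega$ in the unit sphere of $p^\perp$, put
$$v(t,\omega)=f(\cos r\,p+\sin r\,\omega),\qquad t=\log\tan(r/2).$$
By (F1) and (F2), every tangent map of $u$ at $p$ has the form $Qy/|y|$, where $y$ is the projection to $p^\perp$. So for every sequence $t_k\to-\infty$, the maps $v(t_k+\cdot,\cdot)$ subconverge smoothly on compact sets to some $Q\omega$. In particular $p$ is an isolated singular point of $f$, and finiteness follows.

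Let $\lambda\ge\mu$ be the singular values of $v(t,\cdot):S^2\to S^2$, let $\tau$ be its tension field, and let $W=\partial_tv$. As $t\to-\infty$, we have $\lambda,\mu\to1$ and $W\to0$ uniformly. After a reflection of the target, $v(t,\cdot)$ has degree one and Jacobian $\lambda\mu$ for very negative $t$. Then $e=P+K$, where
$$
P(t)=\int_{S^2}|d_\omega v|^2-8\pi=\int_{S^2}(\lambda-\mu)^2,\qquad K(t)=\int_{S^2}|W|^2 .
$$

The metric of $S^3$ is $\sin^2r\,(dt^2+d\omega^2)$, so the harmonic map equation reads
$$\nabla_tW+\cos r\,W+\tau=0.$$
Since $P'=-2\int\langle\tau,W\rangle$, this gives $K'=P'-2\cos r\,K$. Hence
$$\big(\sin^2r\,(P-K)\big)'=2\sin^2r\cos r\,P\ge0 .$$
Integrating from $-\infty$ gives $K\le P$ for very negative $t$.

The second variation formula for the energy on $S^2$, combined with the equation, gives
$$
\tfrac12(P''+\cos r\,P')\ \ge\ \int_{S^2}\big(|\tau|^2+|\nabla_\omega W|^2-\lambda^2|W|^2\big). \tag{3}
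$$
To estimate the right side, let $(e_1,e_2)$ be a local oriented orthonormal frame on $S^2$. Consider a Hermitian line bundle with curvature $R(e_1,e_2)=-i\varkappa$. For any section $\sigma$, integration by parts gives
$$\int|\nabla_1\sigma\pm i\nabla_2\sigma|^2=\int\big(|\nabla\sigma|^2\mp\varkappa|\sigma|^2\big).$$
Therefore
$$\int|\nabla\sigma|^2\ge\int\varkappa|\sigma|^2,\qquad \int|\nabla_1\sigma-i\nabla_2\sigma|^2\ge2\int\varkappa|\sigma|^2.$$

Apply the first inequality to $W$, a section of $v^*TS^2$, where $\varkappa=\lambda\mu$. Apply the second to
$$\sigma=\big(dv(e_1)+i\,dv(e_2)\big)\otimes e_1 .$$
This is a frame-independent section of $v^*TS^2\otimes_{\mathbb C}TS^2$, where $\varkappa=1+\lambda\mu$. It satisfies $|\sigma|=\lambda-\mu$ and $\nabla_1\sigma-i\nabla_2\sigma=\tau\otimes e_1$.

The right side of (3) is thus at least
$$
2\int(1+\lambda\mu)(\lambda-\mu)^2-\int\lambda(\lambda-\mu)|W|^2\ \ge\ (4-o(1))P-o(1)K .
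$$
Since $K\le P$, we obtain $P''+\cos r\,P'\ge6P$ on some interval $(-\infty,t_0]$.

The function $e^{2t}$ satisfies the opposite inequality. Choose $C$ with $P(t_0)\le Ce^{2t_0}$. Then $P-Ce^{2t}$ tends to zero at $-\infty$ and cannot have a positive maximum. Hence $K\le P\le Ce^{2t}$, which proves the lemma. ∎

## 4. An averaged comparison inequality

We compare $u$ with $(u+Hb)/|u+Hb|$, where $b\in S^2$ and $H$ is a function. For $u=y/|y|$ and $H=s/|y|$, this competitor is exactly a translate of $u$. That is why we allow $H$ to have poles.

For $H\ge0$, $H\neq1$, define
$$
m(H)=\frac12\int_{-1}^1\frac{dc}{1+2Hc+H^2}=\frac1{2H}\log\frac{1+H}{|1-H|},
$$
$$
\beta(H)=\frac12\int_{-1}^1\frac{(1-c^2)\,dc}{(1+2Hc+H^2)^2}=\frac{(1+H^2)m-1}{2H^2},
$$
$$
\alpha(H)=m-\tfrac12H^2\beta,\qquad F(H)=\frac{1+(H^2-1)m}{H}.
$$
We have $0\le\alpha,\beta\le m$. The function $m$ has a logarithmic singularity at $1$, where we set $m(1)=\infty$, and it is $O(H^{-2})$ at infinity. As $H\to0$,
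$$
\alpha=1+O(H^4),\qquad \beta=\tfrac23+O(H^2),\qquad F=\tfrac23H+O(H^3). \tag{4}
$$
The function $F$ is locally absolutely continuous, also across $H=1$, and $F(\infty)=0$. Direct differentiation gives
$$
F'=\beta+\frac{2(\alpha-1)}{H^2},\qquad (HF)'=2H\beta,\qquad \Big(\frac FH\Big)'=\frac{4(\alpha-1)}{H^3}. \tag{5}
$$
In particular,
$$
\int_0^\infty\frac{\alpha-1}{H^3}\,dH=-\frac16,\qquad \int_0^\infty\frac{|\alpha-1|}{H^4}\,dH<\infty. \tag{6}
$$

**Lemma 2.** *Let $u:\mathbb R^4\to S^2$ be a minimizer that is smooth outside a finite union $Z$ of rays. Let $H\ge0$ be locally Lipschitz outside $Z$ and compactly supported in a ball $B$. Suppose that*
$$\int_Bm(H)\big(|du|^2+|\nabla H|^2\big)<\infty.$$
*Then*
$$
\int\Big[(\alpha(H)-1)|du|^2+\beta(H)|\nabla H|^2\Big]\ \ge\ 0. \tag{7}
$$

*Proof.* For $b\in S^2$ put $w=u+Hb$ and $u_b=w/|w|$. The average of $|w|^{-2}$ over $b$ is $m(H)$. By Fubini's theorem, for almost every $b$ we have $w\ne0$ almost everywhere and $|dw|/|w|\in L^2(B)$.

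For such $b$, the bounded maps $w/\sqrt{|w|^2+\varepsilon}$ are locally Lipschitz outside $Z$, with gradients bounded by $|dw|/|w|$. Since $Z$ has codimension three, they belong to $W^{1,2}(B)$. Letting $\varepsilon\to0$ shows that $u_b$ is an admissible competitor.

Put $c=b\cdot u$, so that $|w|^2=1+2Hc+H^2$. Then
$$
|\partial_ku_b|^2=\frac{|\partial_ku+b\,\partial_kH|^2}{|w|^2}-\frac{\big(H\,b\cdot\partial_ku+(c+H)\partial_kH\big)^2}{|w|^4}.
$$
First average over the circle of those $b$ with a given value of $c$. There $b\cdot\partial_ku$ has mean zero and mean square $\frac12(1-c^2)|\partial_ku|^2$. Also $|w|^2-(c+H)^2=1-c^2$.

Averaging next over $c$ shows that the mean of $|du_b|^2$ is $\alpha(H)|du|^2+\beta(H)|\nabla H|^2$. Minimality gives (7). ∎

## 5. Proof of Theorem A

Let $u$ be a nonconstant homogeneous minimizer and let $f=u|_{S^3}$.

### Step 1. Any two singular points of $f$ are antipodal

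Let $p\ne q$ be singular points at distance $d\in(0,\pi]$. There may be other singular points. The radial function
$$G(r)=\frac{\pi-r}{\pi\sin r}$$
is smooth and satisfies $\Delta G=G$ on $S^3$ minus its pole. Put
$$h_*=G(\operatorname{dist}(\cdot,p))+G(\operatorname{dist}(\cdot,q)).$$
Near either pole, with $r$ the distance to that pole,
$$
h_*=\cot r+\gamma+k,\qquad \gamma=G(d)-\frac1\pi,
$$
where $k$ is Lipschitz and vanishes at the pole. If $d<\pi$, then $\gamma>0$, because $\pi-d>\sin d$. It therefore suffices to prove $\gamma\le0$.

Fix a small $\delta>0$, and let $U=S^3\setminus(D_\delta(p)\cup D_\delta(q))$. Cut off $k$ between radii $\delta$ and $2\delta$. This gives a positive function $h$ that equals $\cot r+\gamma$ on the two $\delta$-balls and equals $h_*$ outside the two $2\delta$-balls. Moreover $|\nabla(h-h_*)|\le C$, independently of $\delta$.

Green's formula for $h_*$ on $U$ gives
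$$
\int_U|\nabla h|^2+\int_{S^3}h^2=\int_U\big(|\nabla h_*|^2+h_*^2\big)+O(\delta)=8\pi(\cot\delta+\gamma)+O(\delta). \tag{8}
$$

Keeping $\delta$ fixed, we expand the following quantities as $s\downarrow0$:
$$
I(s)=\int_{S^3}\Big[(\alpha(sh)-1)|df|^2+s^2\beta(sh)|\nabla h|^2\Big],\qquad M(s)=\int_{S^3}\beta(sh)h^2 .
$$
On $U$ the function $h$ is bounded and $|df|^2$ is integrable. By (4), the contribution of $U$ to $I(s)$ is $\frac23s^2\int_U|\nabla h|^2+O(s^4)$.

Each of the two balls contributes
$$
4\pi\int_0^\delta\Big[2(\alpha(sh)-1)+\frac{s^2\beta(sh)}{\sin^2r}\Big]dr+\int_0^\delta(\alpha(sh)-1)\,e(r)\,dr. \tag{9}
$$
Substitute $H=sh$. Then
$$|dr|=\frac{\sin^2r}{s}\,dH,\qquad \sin^2r=\frac1{1+(h-\gamma)^2}=\frac{s^2}{H^2}+\frac{2\gamma s^3}{H^3}+O\Big(\frac{s^4}{H^4}\Big).$$
Lemma 1 gives $e(r)\le Cs^2/H^2$, so the last integral in (9) is $O(s^3)$ by (6).

Put $h_0=\cot\delta+\gamma$. By (4)–(6), the expression (9) equals
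$$
4\pi\int_{sh_0}^\infty\Big[sF'+\gamma s^2\Big(\frac FH\Big)'\Big]dH+O(s^3)=-\frac{8\pi}3s^2(h_0+\gamma)+O(s^3).
$$
Hence
$$
I(s)=\tfrac23s^2I_0+O(s^3),\qquad I_0=\int_U|\nabla h|^2-8\pi(\cot\delta+2\gamma). \tag{10}
$$

The same substitution shows that the integral of $m(sh)(|df|^2+s^2|\nabla h|^2+h^2)$ over $\{sh>\frac12\}$ is $O(s)$. On $\{sh\le\frac12\}$ this integrand is at most $C(|df|^2+h^2)$, because $|\nabla h|\le Ch^2$. Consequently $M(s)\to\frac23\int h^2$.

These bounds also show that Lemma 2 applies, for small $\varepsilon$, to
$$H(\rho\theta)=\varepsilon\eta(\rho)h(\theta),\qquad \theta\in S^3,\quad 0\le\eta\in C_c^\infty(0,\infty).$$
It gives
$$
0\le\int_0^\infty\Big[\rho\,I(\varepsilon\eta)+\varepsilon^2\rho^3\eta'^2M(\varepsilon\eta)\Big]d\rho .
$$
Divide by $\frac23\varepsilon^2$ and let $\varepsilon\to0$:
$$0\le I_0\int\rho\eta^2\,d\rho+\Big(\int_{S^3}h^2\Big)\int\rho^3\eta'^2\,d\rho .$$
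The infimum of $\int\rho^3\eta'^2/\int\rho\eta^2$ is $1$. Indeed, for $\eta=\rho^{-1}\chi(\log\rho)$ this quotient is $1+\int\chi'^2/\int\chi^2$. So (8) and (10) yield
$$0\le I_0+\int_{S^3}h^2=-8\pi\gamma+O(\delta).$$
Letting $\delta\to0$ gives $\gamma\le0$. Thus $d=\pi$.

### Step 2. If $f$ is singular, then $u$ is $\Psi$ up to isometries

A single singular point is impossible, since it would have degree zero. By Step 1, the singular set of $f$ is therefore $\{p,-p\}$.

All the spheres $\partial D_\vartheta(p)$, $0<\vartheta<\pi$, then have degree $\pm1$. Their tangential energy is at least $8\pi$, so
$$e(\vartheta)\ge\int_{\partial D_\vartheta(p)}|\partial_\vartheta f|^2\ge0 .$$
By Lemma 1 at both poles,
$$\kappa:=\int_0^\pi\frac{e(\vartheta)}{\sin^2\vartheta}\,d\vartheta<\infty .$$
It suffices to show that $\kappa=0$. For then $\partial_\vartheta f=0$, so $u$ is invariant under translations along $p$, and (F2) applies.

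Write $x=y+zp$ with $y\perp p$, and now let $r=|y|$. By homogeneity, the integral of $|du|^2$ over the two-sphere with given $(r,z)$ is $8\pi+E(r,z)$, where $E(r,z)=e(\vartheta)$ and $z=r\cot\vartheta$. Thus
$$
0\le E\le\frac{Cr^2}{r^2+z^2},\qquad \int_{\mathbb R}E(r,z)\,dz=\kappa r. \tag{11}
$$

For $R>2$, let $\chi(\rho)$ equal $1$ on $[0,R]$, equal $2-\log\rho/\log R$ on $[R,R^2]$, and vanish beyond $R^2$. Put
$$\zeta(r,z)=\chi(\max\{r,|z|\}),\qquad H=\zeta/r .$$
For $r\le R$, the function $\zeta=\chi(|z|)$ is independent of $r$. This region contains $\{H>\frac12\}$, and the substitution $r=\zeta/H$ there verifies the integrability hypothesis of Lemma 2.

The first two identities in (5) give the pointwise identity
$$
2(\alpha(H)-1)+r^2\beta(H)|\nabla H|^2=\beta(H)|\nabla\zeta|^2-\partial_r\big(\zeta F(H)\big).
$$
The last term integrates to zero over $r\in(0,\infty)$. So (7) becomes
$$
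0\le\iint(\alpha(H)-1)E\,dr\,dz+4\pi\iint\beta(H)|\nabla\zeta|^2\,dr\,dz. \tag{12}
$$

The second integral is $O(1/\log R)$. Indeed, $\beta(H)$ is bounded for $r\ge2$, while $\int_0^2\beta(H)\,dr$ is bounded uniformly in $z$.

We estimate the first integral using (4), (6) and (11). The region $r\ge R$ contributes $O(R^{-2})$. The region $r\le R\le|z|$ contributes $O(R^{-1})$. On the remaining region $H=1/r$. Letting $R\to\infty$ in (12), we obtain
$$
0\le\kappa\int_0^\infty\big(\alpha(1/r)-1\big)\,r\,dr=-\frac\kappa6 .
$$
Hence $\kappa=0$.

### Step 3. If $f$ is smooth, then $u$ is $\Phi$ up to isometries

This is the case treated in [Ri, GGZ], and we follow their ideas. The second variation
$$\mathcal Q(V)=\int\big(|\nabla V|^2-|du|^2|V|^2+|du^*V|^2\big)$$
is nonnegative. The fields $V_k=\partial_ku$ are Jacobi fields. Thus $\mathcal Q(\eta V_k)=\int|\nabla\eta|^2|V_k|^2$ for $\eta\in C_c^\infty(\mathbb R^4\setminus\{0\})$.

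The complex structure $J$ of $S^2$ is parallel. In terms of the singular values of $du$,
$$\sum_k|du^*V_k|^2=\lambda^4+\mu^4,\qquad \sum_k|du^*JV_k|^2=2\lambda^2\mu^2 .$$
Therefore
$$0\le\sum_k\mathcal Q(\eta JV_k)=\int\big(|du|^2|\nabla\eta|^2-(\lambda^2-\mu^2)^2\eta^2\big).$$
By homogeneity, radial logarithmic cutoffs force $\lambda\equiv\mu$. By (F4), after an isometry we have $u(x)=w(\bar xix)$, where $w(y)=g(y/|y|)$.

For every $\tilde w\in W^{1,2}(B^3,S^2)$, the coarea formula gives
$$\int_{B^4}\big|d\big(\tilde w(\bar xix)\big)\big|^2=\pi\int_{B^3}|d\tilde w|^2 .$$
Hence $w$ is minimizing, and $g\in O(3)$ by (F2). This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Let $u:\mathbb R^4\to S^2$ be a nonconstant minimizer. By (F1) and (F3), the maps $u(R\,\cdot)$ subconverge as $R\to\infty$ to nonconstant homogeneous minimizers. By Theorem A, $\Theta(0,\infty)$ is $4\pi^2$ or $8\pi^2$.

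In the first case, $u$ has nonzero degree on some large round two-sphere, so it has a singular point $x_0$. Theorem A gives
$$\Theta(x_0,0^+)\ge4\pi^2=\Theta(x_0,\infty).$$
Thus $u$ is homogeneous about $x_0$, and it equals $\Psi$ up to isometries.

From now on $\Theta(0,\infty)=8\pi^2$. All the limits are then Hopf cones. Hence $u$ is smooth outside a compact set, and the convergence is smooth on annuli.

### Step 1. Asymptotics at infinity

We use the standard argument for integrable cones [AA, Si]. Put $v(t,\theta)=u(e^t\theta)$ and $W=\partial_tv$. Let $\mathcal E(t)$ and $\tau$ be the energy and tension field of $v(t,\cdot)$ on $S^3$. Unmarked norms are $L^2(S^3)$ norms.

The equation $\nabla_tW+2W+\tau=0$ gives $(\mathcal E-\|W\|^2)'=4\|W\|^2$. Hence
$$Y(t):=4\int_t^\infty\|W\|^2=\mathcal E(\infty)-\mathcal E(t)+\|W(t)\|^2 .$$
By the integrability in (F5), the Łojasiewicz inequality holds with optimal exponent in a $C^3$ neighbourhood of each Hopf map [Si, §3.14]. Its constants are invariant under isometries. Thus, for large $t$,
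$$|\mathcal E(\infty)-\mathcal E(t)|\le C\|\tau\|^2.$$

Since $W$ is a Jacobi field of $u$, interior estimates bound each of its $C^k$ norms at time $t$ by a multiple of $(Y(t-1)-Y(t+1))^{1/2}$. Using the equation to bound $\tau$, we find
$$Y(t+1)\le Y(t)\le C\big(Y(t-1)-Y(t+1)\big).$$
So $Y$ decays exponentially, and $v(t,\cdot)$ converges exponentially in every $C^k$ to a single Hopf map. After isometries, we may take this map to be $\Phi$.

Write $v=\exp_\Phi\xi$, and let $\mathcal J$ be the Jacobi operator of $\Phi|_{S^3}$. Then
$$\xi_{tt}+2\xi_t-\mathcal J\xi=\mathcal N,$$
where $\mathcal N$ is at least quadratic in $\xi$ and its derivatives. The translation fields $d\Phi(A)|_{S^3}$, $A\in\mathbb R^4$, form a four-dimensional space on which $\mathcal J=-1$. By (F5), $\mathcal J\ge0$ on its orthogonal complement. Split $\xi=\xi^-+\xi^+$ accordingly.

Suppose that $\mathcal N=O(e^{-\sigma t})$, with $0<\sigma<2$ and $\sigma\ne1$. Then, weakly,
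$$\|\xi^+\|''+2\|\xi^+\|'\ge-Ce^{-\sigma t}.$$
Comparison with a multiple of $e^{-\sigma t}$ gives $\|\xi^+\|=O(e^{-\sigma t})$. Also $(e^t\xi^-)''=O(e^{(1-\sigma)t})$. Hence
$$\xi=e^{-t}d\Phi(tA+B)+O(e^{-\sigma t})$$
for some $A,B\in\mathbb R^4$. Elliptic estimates give the same expansion for derivatives.

Since $\mathcal N$ is quadratic, finitely many repetitions reach $\sigma=3/2$. Setting $X(x)=x+A\log|x|+B$, we obtain
$$
|u-\Phi\circ X|+|x|\,|d(u-\Phi\circ X)|=O(|x|^{-3/2}). \tag{13}
$$

### Step 2. $Du=0$

For large $R$, let $u_R(x)=\Phi(x+A\log R+B)$. Then $Du_R=0$. On $B_{2R}\setminus B_R$, (13) gives
$$|u-u_R|+R\,|d(u-u_R)|\le C\big(|A|R^{-1}+R^{-3/2}\big).$$
Interpolate between $u_R$ and $u$ on this annulus and project to $S^2$. The resulting competitor $w$ equals $u_R$ in $B_R$ and $u$ outside $B_{2R}$. By (1) and minimality,
$$
\int_{B_{2R}}|Du|^2\le\int_{B_{2R}\setminus B_R}|Dw|^2\le C\big(|A|^2+R^{-1}\big). \tag{14}
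$$
Thus $Du\in L^2(\mathbb R^4)$. By (13), $D(\Phi\circ X)$ is also square integrable near infinity.

On the other hand,
$$d(\Phi\circ X)=d\Phi_X+d\Phi_X(A)\otimes d\log|x|.$$
The first summand contributes nothing to $D$, and the second has rank at most one. Hence
$$\tfrac12|D(\Phi\circ X)|^2=|d\Phi_X(A)|^2/|x|^2 .$$
If $A\ne0$, the integral of this function diverges logarithmically. So $A=0$, and (14) gives $Du=0$.

### Step 3. Solving $Du=0$

We use the twistor correspondence, in the manner of Salamon and Viaclovsky [SV]. Regard $\mathbb H^2$ as $\mathbb C^4$ by right multiplication. The map
$$[p:xp]\longmapsto(x,n)=(x,pip^{-1})$$
identifies $\mathbb{CP}^3\setminus\ell$ with $\mathbb H\times S^2$, where $\ell$ is the line $\{p=0\}$. The complex structure becomes $(\xi,\eta)\mapsto(\xi n,\eta n)$. The involution $\iota(x,n)=(x,-n)$ is induced by right multiplication by $j$.

The equation $Du=0$ says that the graphs of $u$ and $-u$ over the regular set are complex surfaces. Their complex orientations project to the same fixed orientation of $\mathbb R^4$. Let $T$ be the sum of the two currents of integration. It has locally finite mass, because the area element of each graph is at most $C(1+|du|^2)$.

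We claim that $\partial T=0$. It suffices to show that
$$\int(\mathrm{id},u)^*d\omega=0$$
for every compactly supported $\iota$-invariant $3$-form $\omega$.

The antipodal map reverses the orientation of $S^2$. So the part of $\omega$ of degree two in $dn$ has zero integral on each fibre, and is exact along the fibres. After subtracting a compactly supported exact form, we may assume that $\omega$ has degree at most one in $dn$.

Extend $\omega$ to a compactly supported form on $\mathbb R^4\times\mathbb R^3$ with the same property. The integrand is then at most quadratic in $du$. The integral vanishes for mollifications of $u$ by Stokes' theorem, and hence for $u$. This proves the claim.

By King's theorem [K], a closed locally integer rectifiable current with positively oriented complex tangent planes is a holomorphic chain. By the Remmert–Stein and Chow theorems, the closure of $\operatorname{supp}T$ in $\mathbb{CP}^3$ is an algebraic surface.

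The fibre over a regular point of $u$ is a projective line that meets this surface transversally in exactly two points. So the surface is a quadric $\{\mathcal F=0\}$. It is $\iota$-invariant, so we may normalize the quadratic form to satisfy $\mathcal F(Zj)=\overline{\mathcal F(Z)}$.

Such quadratic forms make up a real vector space of dimension $10$. So do the skew-Hermitian quaternionic $2\times2$ matrices $\mathcal A$. Define $\mathcal F_{\mathcal A}(Z)\in\mathbb C$ by
$$Z^*\mathcal AZ\in\mathbb Ri+j\,\mathcal F_{\mathcal A}(Z).$$
This is an injective linear map from the second space to the first. Hence $\mathcal F=\mathcal F_{\mathcal A}$ for some $\mathcal A\ne0$.

For $Z=(p,xp)$ we have $Z^*\mathcal AZ=\bar p\,\phi(x)\,p$, with $\phi$ of the form (2). Thus $\mathcal F(Z)=0$ exactly when $\phi(x)$ is a real multiple of $n$. It follows that $u=\pm\phi/|\phi|$ outside $\operatorname{sing}u\cup\{\phi=0\}$.

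This closed set has dimension at most one. Its complement is therefore connected, and the sign is constant. Theorem B now follows from §2. ∎

## 7. Proof of Theorem C

**Part 1.** By Theorem A, a singular point $x_0$ has density $4\pi^2$ or $8\pi^2$. In the second case all its tangent maps are Hopf cones. Then $x_0$ is isolated: singular points $x_k\to x_0$ would produce, at the scales $|x_k-x_0|$, a tangent map that is singular at a unit vector.

For the first case we use the Reifenberg argument of [HL], in the following form.

> $(*)$ There are universal $\varepsilon_0,c_0>0$ with this property. If $x_0$ is singular, $B_{r_0}(x_0)\subset\Omega$ and $\Theta(x_0,r_0)\le4\pi^2+\varepsilon_0$, then $\operatorname{sing}u\cap B_{c_0r_0}(x_0)$ lies in an embedded open Hölder arc contained in $\operatorname{sing}u$.

To prove $(*)$, take a singular point $x\in B_{\varepsilon_0r_0}(x_0)$ and a radius $r\le r_0/2$. Monotonicity gives
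$$4\pi^2\le\Theta(x,r)\le4\pi^2+C\varepsilon_0.$$
By compactness and Theorem A, if $\varepsilon_0$ is small then $u$ is as close as we wish, in each such ball, to an isometric copy of $\Psi$ centred at $x$.

In $B_{r/2}(x)$, the singular points lie near the axis of that copy, by (F1). Conversely, there are singular points near every point of the axis, because $u$ has nonzero degree on small linking spheres. Thus $\operatorname{sing}u$ is uniformly close to a line in scaled Hausdorff distance, at all these points and scales. Reifenberg's topological disc theorem [Re] gives $(*)$, and Part 1 follows.

**Part 2.** Suppose the assertion fails. After rescaling, there are minimizers $u_k$ on $B_k$ with singular points $0$ and $x_k$ in different components, where $|x_k|=1$. By (F1) and (F3), a subsequence converges to an entire minimizer $u_\infty$ that is singular at $0$ and at $x_\infty=\lim x_k$.

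By Theorem B, $\operatorname{sing}u_\infty$ is a line or a circle, and its points have density $4\pi^2$. Choose a compact arc $\Gamma$ in it joining $0$ to $x_\infty$. Choose $r_0$ such that $\Theta_{u_\infty}(x,r_0)\le4\pi^2+\varepsilon_0/2$ on $\Gamma$. Finally, choose a finite chain of points of $\Gamma$ from $0$ to $x_\infty$, with steps shorter than $c_0r_0/2$.

By the degree argument above, each point of the chain is a limit of singular points of $u_k$. At the two ends we take these to be $0$ and $x_k$. For large $k$, strong convergence and $(*)$ place consecutive singular points in the same component of $\operatorname{sing}u_k$. So $0$ and $x_k$ lie in the same component, a contradiction. ∎
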